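# Random points in relaxations of the cut polytope: its volume, and average-case lower bounds for all small semidefinite programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Almost every correlation matrix is a convex combination of cuts. This determines the volumes of the cut polytope and the Boolean quadric polytope up to a factor $1+o(1)$. A slightly shrunken random correlation matrix of small linear rank lies outside the cut polytope, yet it lies in every semidefinite relaxation of size $\exp(cn/\log^2 n)$. Hence no such relaxation beats the eigenvalue bound for the Sherrington–Kirkpatrick model. The same method gives the optimal size lower bound $n^{\Omega(\log n)}$ for planted clique.

## 1. Results

Speakman and Lee [1], following Lee and Morris, judge a relaxation of a product of variables by its volume. That is, they ask where a random point falls, rather than what the worst objective does. We apply this idea to all products $x_ix_j$ at once. In place of their triangulations, we show that a random point belongs to a convex set by planting a solution and averaging.

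Put $N=\binom n2$ and $\mathrm{CUT}_n=\operatorname{conv}\{(x_ix_j)_{i<j}:x\in\{\pm1\}^n\}\subset\mathbb R^N$. The elliptope $\mathcal E_n\supseteq \mathrm{CUT}_n$ consists of the positive semidefinite matrices with unit diagonal, identified with their entries above the diagonal.

Let $W_{n,d}$ be the Gram matrix of $n$ independent uniform unit vectors in $\mathbb R^d$. For $d\ge n$ its density is proportional to $(\det W)^{(d-n-1)/2}$, so $W_{n,n+1}$ is uniform on $\mathcal E_n$. Also $\operatorname{vol}\mathcal E_n=\prod_{k=1}^{n-1}B(\frac12,\frac{k+1}2)^k$, where $B$ is the beta function. See [2] for both facts.

An *SDP relaxation of size $R$* of a set $\mathcal X$ is a set
$$K=\{z:\ \exists w,\ (z,w)\in\mathcal A,\ Q(z,w)\succeq0\}\supseteq\mathcal X,$$
where $\mathcal A$ is an affine space and $Q$ is an affine map into symmetric $R\times R$ matrices. No symmetry or computability is assumed. The set $K$ is fixed before the random instance is drawn. "Whp" means with probability $1-o(1)$.

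**Theorem 1.** $\operatorname{vol}\mathrm{CUT}_n/\operatorname{vol}\mathcal E_n\to1$.

The Boolean quadric polytope is the convex hull of the graph of all pairwise products on $[0,1]^n$. It is an affine image of $\mathrm{CUT}_{n+1}$ with Jacobian $2^{-n^2}$. So its volume is $(1+o(1))\,2^{-n^2}\prod_{k=1}^{n}B(\frac12,\frac{k+1}2)^k$.

**Theorem 2.** Fix $\beta,\gamma,\varepsilon\in(0,1)$. There is $c>0$ such that every SDP relaxation $K$ of $\mathrm{CUT}_n$ of size at most $\exp(cn/\log^2n)$ has the following properties.

1. Whp $\beta W_{n,\lceil\gamma n\rceil}\in K$.
2. For independent standard Gaussians $J_{ij}$, whp $\sup_{z\in K}\sum_{i<j}J_{ij}z_{ij}\ge(1-\varepsilon)n^{3/2}$.

The true maximum in part 2 is about $0.763\,n^{3/2}$ by the Parisi formula, while the top eigenvalue certifies $(1+o(1))n^{3/2}$. An exact formulation of size $2^n$ exists, so the exponent is optimal up to the factor $\log^2 n$, which I have not removed.

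**Theorem 3.** There is an absolute $c>0$ with the following property. Fix $\varepsilon\in(0,\frac12)$, and let $K$ be an SDP relaxation of $\{xx^T:x\in\{0,1\}^n\}$ of size at most $n^{c\varepsilon^2\log n}$. Whp over $G\sim G(n,\frac12)$, some $X\in K$ satisfies
$$\operatorname{tr}X=(1+o(1))n^{1/2-\varepsilon},\qquad |X_{ij}|\le n^{-c\varepsilon^2\log n}\ \text{ for all non-edges }ij.$$

Thus relaxing $\omega(G)=\max_x\big(\sum_i x_i-\sum_{ij\notin E}x_ix_j\big)$ over $K$ gives at least $(1-o(1))n^{1/2-\varepsilon}$, although $\omega(G)\sim2\log_2n$. The size $n^{\Omega(\log n)}$ is optimal (Section 6).

### Previous results

*Volume.* Ko, Lee and Steingrímsson [3] computed the volume of the McCormick relaxation of the Boolean quadric polytope in 1997. For the hull itself, formulas are known for sparse graphs [4]. Avis, Devroye and Deza [5] recently showed that $\log\operatorname{vol}\mathrm{CUT}_n$ and $\log\operatorname{vol}\mathcal E_n$ have the same leading term. Theorem 1 gives the asymptotics of the volume itself.

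*Random instances.* The known semidefinite lower bounds concern particular hierarchies, chiefly sum-of-squares (SoS). They reach degree $\Omega(\varepsilon^2\log n)$ for planted clique, with the non-edge constraints holding exactly [6], and degree $n^\delta$ for a small $\delta>0$ for the Sherrington–Kirkpatrick model [7]. Theorems 2 and 3 cover all SDP relaxations. Even for SoS, Theorem 2 raises the degree to $n^{1-o(1)}$, as the low-degree calculation of [8] predicted.

*General formulations.* Lee, Raghavendra and Steurer [9] proved worst-case SDP lower bounds. Brown-Cohen and Raghavendra [10] proved average-case bounds for linear programs. A December 2026 preprint [11] announces exponential SDP lower bounds for constraint satisfaction problems. I have not had access to its text, so I claim no priority on those problems and cannot exclude overlap with Sections 3–6.

Theorems 2 and 3 follow from a general result, Theorem 10. It is a rigorous version of the principle, conjectured for SoS in [12], that low-degree indistinguishability of a noise-robust planted problem implies semidefinite lower bounds. Its hypothesis is stronger than a bound on the low-degree likelihood ratio alone.

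### Conventions

The symbols $O_P$ and $o_P$ denote bounds in probability. We use twice the fact that
$$\mathrm{CUT}_n\text{ contains the Euclidean ball of radius }1/18\text{ about }0.\tag{1}$$
To see this, take a unit vector $w$ and put $g=\sum w_{ij}x_ix_j$. Then $\mathbb Eg=0$ and $\|g\|_2=1$, and Bonami's inequality gives $\|g\|_4\le3$. By Hölder $\|g\|_1\ge1/9$, so $\max g\ge1/18$.

## 2. Proof of Theorem 1

Let $d=n+1$, and let $W$ be the Gram matrix of the random unit vectors $v_1,\dots,v_n$. Whp
$$\|W\|_{\rm op}\le C,\qquad \max_{i\ne j}|W_{ij}|\le n^{-1/3},\qquad W\succeq n^{-3}I.\tag{2}$$
The first two bounds are standard. The third holds because $\{W\in\mathcal E_n:W\succeq\lambda I\}=(1-\lambda)\mathcal E_n$ in $\mathbb R^N$.

Let $u$ be uniform on the sphere of radius $\sqrt d$, and put $y_i=\langle u,v_i\rangle$ and $\eta=n^{-6}$. By continuity there is a closed interval $\mathcal I\ni1$ of length $\eta$ with $\mathbb E[y_i^2\mid |y_i|\in\mathcal I]=1$. Put
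$$\varphi(y)=\frac{\mathbf 1[|y|\in\mathcal I]}{\Pr(|y_i|\in\mathcal I)},\qquad\psi=\varphi-1,\qquad L(u)=\prod_i\varphi(y_i).$$
Then $\psi(y_i)$ is orthogonal to $1,y_i,y_i^2,y_i^3$, and hence to all polynomials in $u$ of degree at most 3. Also $\mathbb E[\psi(y_i)y_i^a]=O(1)$ for fixed $a$.

Let $\Sigma$ be the compact set where $L>0$. Let $\mathcal V$ be the space of symmetric $d\times d$ matrices $J$ with $\operatorname{tr}J=0$ and $v_i^TJv_i=0$ for all $i$.

**Proposition 4.** Uniformly over $J\in\mathcal V$ with $\|J\|_F=1$, the function $f(u)=u^TJu$ satisfies
$$\mathbb E_u[Lf]=O_P(n^{-1/2}),\qquad \mathbb E_u[Lf^2]=2+o_P(1),\qquad\mathbb E_u[Lf^3]=O_P(1).$$

*Proof of Theorem 1.* If $f\le0$ on $\Sigma$, Cauchy–Schwarz gives $(\mathbb E Lf^2)^2\le(\mathbb ELf)(\mathbb ELf^3)$. By the proposition, whp this fails for every nonzero $J\in\mathcal V$. By separation, there is then a probability measure $\nu$ on $\Sigma$ such that $M=\mathbb E_\nu uu^T-I$ is orthogonal to $\mathcal V$. So
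$$M=c_0I+\sum_ic_iv_iv_i^T,\qquad \operatorname{tr}M=0,\qquad|v_i^TMv_i|\le3\eta.$$

Testing on a unit vector orthogonal to all $v_i$ gives $|c_0|\le\|M\|_F$. The Gram matrix of the $v_iv_i^T$ is the entrywise square $W\circ W$, which is $\succeq n^{-3}I$ by (2) and the Schur product theorem. So $c=(c_1,\dots,c_n)$ satisfies
$$|c|\le n^{3/2}\|M-c_0I\|_F=O(n^2)\|M\|_F.$$
Since $\|M\|_F^2=\sum_i c_iv_i^TMv_i\le3\eta\sqrt n\,|c|$, we get $\|M\|_F=O(n^{5/2}\eta)$. Therefore
$$W_{ij}=\mathbb E_\nu[\operatorname{sgn}y_i\operatorname{sgn}y_j]+O(n^{5/2}\eta).$$
Thus whp $W$ is within distance $O(n^{-5/2})$ of $\mathrm{CUT}_n$, and by (1) it lies in $(1+Cn^{-5/2})\mathrm{CUT}_n$. Finally, $(1+Cn^{-5/2})^N\to1$. ∎

*Proof of Proposition 4.*

**Step 1: the two-point function.** For $u,u'$ on the sphere with $s=\langle u,u'\rangle/d$, let
$$\kappa(s)=\mathbb E_v[\psi(\langle u,v\rangle)\psi(\langle u',v\rangle)].$$
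This function is even, and $-1\le\kappa\le\|\varphi\|_\infty=O(n^6)$. The two inner products have joint density
$$p_s(y,y')=\frac{d-2}{2\pi d\sqrt{1-s^2}}\Big(1-\frac qd\Big)_+^{(d-4)/2},\qquad q=\frac{(y+y')^2}{2(1+s)}+\frac{(y-y')^2}{2(1-s)}.$$
So $1+\kappa(s)$ is the integral of $p_s$ over $|y|,|y'|\in\mathcal I$, divided by $\Pr(|y_i|\in\mathcal I)^2=(1+O(1/n))\,4\eta^2/(2\pi e)$. On that region $q\ge2(1-\eta)^2/(1\pm s)$, where the sign is that of $yy'$. Hence $\sqrt{1-s^2}\,(1+\kappa(s))\le\Phi(s)+O(1/n)$, where
$$\Phi(s)=\tfrac12\big(e^{s/(1+s)}+e^{-s/(1-s)}\big)=e^{-s^2/(1-s^2)}\cosh\frac{s}{1-s^2}.$$
For $0<s^2<\frac12$, the bound $\cosh x\le e^{x^2/2}$ gives $\Phi(s)<1$, and it gives $\Phi(s)\le e^{-s^2/2+O(s^4)}$ near 0. For $s^2\ge\frac12$ we have $\Phi(s)\le\frac12(e^{1/2}+e^{-2})<0.9$. Consequently
$$\sqrt{1-s^2}\,\max(1,1+\kappa(s))\le(1+C/n)e^{-cs^2}.\tag{3}$$

On $|s|\le\frac12$, the formula for $p_s$ shows that $\kappa$ and its first four derivatives are bounded uniformly in $n$. So $\kappa(s)=\kappa_0+\kappa_1s^2+O(s^4)$ there.

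For independent uniform $u,u'$, the orthogonality property of $\psi$ gives $\mathbb E\kappa(s)=\mathbb E[s^2\kappa(s)]=0$. The range $|s|>\frac12$ contributes an exponentially small amount. Since $\mathbb Es^2=1/d$ and $\mathbb Es^4=3/(d(d+2))$, both $\kappa_0+\kappa_1/d$ and $\kappa_0+3\kappa_1/(d+2)$ are $O(n^{-2})$. Thus $\kappa_1=O(1/n)$ and $\kappa_0=O(n^{-2})$, so
$$|\kappa(s)|\le C(s^2+1/n)^2\qquad(|s|\le\tfrac12).\tag{4}$$

**Step 2: higher-order terms.** Expand $L=\sum_jL_j$, where $L_j=\sum_{|T|=j}\prod_{i\in T}\psi(y_i)$. Let $\|\cdot\|_{(\ell)}$ be the $L^2$ norm of the projection onto spherical harmonics of degree $\ell$. For fixed $\ell$, the Gegenbauer kernel $Z_\ell$ of this projection satisfies $|Z_\ell(s)|\le Cn^\ell(s^2+1/n)^{\ell/2}$. Independence of the $v_i$ gives
$$\mathbb E_v\|L_{\ge j}\|_{(\ell)}^2=\mathbb E_s\Big[Z_\ell(s)\sum_{i\ge j}\binom ni\kappa(s)^i\Big].$$

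By Taylor's theorem the inner sum is at most $n^j|\kappa|^j\max(1,1+\kappa)^{n-j}$ in absolute value. The density of $s$ is at most $C\sqrt n(1-s^2)^{(n-2)/2}$. For $j\in\{2,3\}$ and $\ell\le6$, (3) and (4) therefore give
$$\mathbb E_v\|L_{\ge j}\|_{(\ell)}^2\le Cn^{\ell+j+1/2}\!\int(s^2+1/n)^{\ell/2+2j}e^{-cns^2}ds+e^{-\Omega(n)}=O(n^{\ell/2-j}).\tag{5}$$

The function $f$ is a harmonic of degree 2, with $\mathbb Ef^2=2d/(d+2)$. Its moments of fixed order are $O(1)$, by comparison with Gaussian $u$. It is orthogonal to $L_0$ and $L_1$, so (5) proves the first estimate.

For $r=2,3$, let $H_r$ be the harmonic component of $f^r$ of degree $2r$. Apply (5) with $j=3$ to $H_r$, and with $j=2$ to $f^r-H_r$. This gives
$$\mathbb E_u[Lf^r]=\mathbb Ef^r+\mathbb E_u[L_1f^r]+\mathbb E_u[L_2H_r]+O_P(n^{(r-3)/2}).$$
It remains to show that the two middle terms are $o(1)$ on the event (2). Write $J_{ij}=v_i^TJv_j$. On that event,
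$$\sum_i|Jv_i|^2=O(1),\qquad\sum_{i,j}J_{ij}^2=O(1).\tag{6}$$

**Step 3: the term $L_1$.** Write $u=yv_i+\sqrt{1-y^2/d}\,w$, with $w$ uniform on the sphere of radius $\sqrt d$ in $v_i^\perp$. Put $\xi=\langle Jv_i,w\rangle$ and $\zeta=w^TJw$. Because $v_i^TJv_i=0$, the compression of $J$ to $v_i^\perp$ is traceless. So $\|\zeta\|_p=O(1)$ and $\|\xi\|_p=O(|Jv_i|)$ for fixed $p$. For $r=2,3$,
$$\mathbb E[f^r\mid y]=(1-y^2/d)^r\,\mathbb E\zeta^r+4\tbinom r2y^2(1-y^2/d)^{r-1}\,\mathbb E[\xi^2\zeta^{r-2}].$$
Only the terms in $y^4$ and $y^6$ survive integration against $\psi$. Their coefficients are $O(n^{-2}+|Jv_i|^2/n)$. Summing over $i$ gives $O(1/n)$.

**Step 4: the term $L_2$.** Regard $H=H_r$ as a homogeneous harmonic polynomial. For $i<j$, let $V=\operatorname{span}(v_i,v_j)$, and let $m_{ij}$ be the maximum of $|H|$ on the unit circle of $V$.

The standard projection formula is $H=\sum_k\alpha_k|u|^{2k}\Delta^k(f^r)$, with $\alpha_k=O(d^{-k})$. Here $\Delta f^2=8|Ju|^2$ and $\Delta f^3=24f|Ju|^2$, and the higher Laplacians are $O(1)$ on unit vectors. On the unit circle of $V$ we have $|f|=O(|J_{ij}|)$. Thus
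$$m_{ij}\le C\big(J_{ij}^2+(|Jv_i|^2+|Jv_j|^2)/n+n^{-2}\big),$$
and (6) gives $\sum m_{ij}=O(1)$.

Write $u=y+w$ with $y\in V$ and $w\perp V$. Averaging $H$ over rotations of $V^\perp$ gives a harmonic polynomial $\sum_kh_k(y)|w|^{2k}$ with $h_0=H|_V$. Harmonicity says that
$$\Delta h_k=-(2k+2)(2k+d-2)h_{k+1},$$
so the coefficients of $h_k$ are $O(d^{-k}m_{ij})$. Now substitute $|w|^2=d-|y|^2$. It follows that $\mathbb E[H\mid y_i,y_j]$ is a polynomial of degree at most 6 with coefficients $O(m_{ij})$.

The pair $(y_i,y_j)$ has density $p_s$ with $|s|\le n^{-1/3}$. Let $\sigma$ be a random sign and $g$ a standard Gaussian. Expanding $\psi=\varphi-1$ and passing to the limit in each of the four terms gives, uniformly in $i,j$,
$$\mathbb E[\psi(y_i)\psi(y_j)y_i^ay_j^b]\to(\mathbb E\sigma^a-\mathbb Eg^a)(\mathbb E\sigma^b-\mathbb Eg^b).$$
For $a+b\le6$ this limit is zero, because $\min(a,b)\le3$. Hence $|\mathbb E_u[L_2H]|\le o(1)\sum m_{ij}=o(1)$. ∎

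## 3. Random averaging produces sums of squares

For small $d/n$ the planted density is no longer close to 1, and we must truncate it to low degree. This section shows that a small SDP cannot detect the resulting loss of positivity. Approximating positive semidefinite functions by low-degree squares is also the strategy of [9], with a different construction.

Let $\Omega$ be a finite product of probability spaces. Each *site* $i\in[n]$ owns a set of coordinates, and these sets may overlap. Let $E_i$ average over the coordinates owned by $i$, and put
$$E_A=\prod_{i\in A}E_i,\qquad\Pi_S=\prod_{i\in S}(1-E_i)\prod_{i\notin S}E_i,\qquad f^{>b}=\sum_{|S|>b}\Pi_Sf.$$
The $\Pi_S$ are mutually orthogonal projections summing to the identity. A function has *degree at most $b$* if $f^{>b}=0$. The degree of a product is at most the sum of the degrees.

Write $A\sim t$ if $A$ contains each site independently with probability $1-e^{-t}$. The parameters add under independent unions. The operators $T_t=\mathbb E_{A\sim t}E_A=\sum_S e^{-t|S|}\Pi_S$ form a symmetric Markov semigroup.

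For a matrix $B$ with $R$ columns, put $|B|^2=\operatorname{tr}(B^TB)/R$. For a matrix-valued function, $\|B\|_p$ is the $L^p$ norm of $|B|$. Let $\mathcal S_D$ be the cone of functions $B^TB$ with $B$ bounded and of degree at most $D$. Distances to it are measured in $\|\cdot\|_2$.

**Theorem 5.** Let $P$ be an $R\times R$ matrix-valued function on $\Omega$ with $0\preceq P\preceq I$, and let $D\ge2$ be an integer. Then
$$\mathbb E_{A\sim t}\operatorname{dist}(E_AP,\mathcal S_D)^2\le R\delta^2$$
in each of the following cases:

- (a) $0<t\le1$ and $\delta=C_t\exp(-c_tD/\log^2D)$, with constants depending only on $t$;
- (b) $t\ge C\log D$ and $\delta=Ce^{-ctD}$, with absolute constants.

By approximating $P$ by its conditional expectations on finite product partitions, we may assume that $\Omega$ is finite. For $P\succeq0$ define
$$\mu(P)=\mathbb E\operatorname{tr}P/R,\qquad\tau_b(P)=\min\{\|B^{>b}\|_2^2:B^TB=P\}.$$
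Any number of rows is allowed. The minimum exists because $R|\Omega|$ rows suffice. We have $\tau_b(P)\le\mu(P)\le\|P\|_2$, and stacking rows shows that $\tau_b$ is subadditive.

Given $B$ and $A$, stack the matrices $\sqrt{\Pr(\omega)}\,B(\omega,\cdot)$ over all values $\omega$ of the coordinates owned by $A$. The result is a factor of $E_A(B^TB)$. This operation is a linear $L^2$ isometry, and it sends $\Pi_SB$ to a function of degree at most $|S\setminus A|$. Therefore
$$\tau_b(E_A(B^TB))\le\sum_{|S\setminus A|>b}\|\Pi_SB\|_2^2.\tag{7}$$
In particular, $\tau_b(E_AP)\le\tau_b(P)$.

**Lemma 6.** Let $P\succeq0$ and $A\sim h$. One can write $E_AP=G+F$ with $G,F\succeq0$, so that
$$\|F\|_2^2\le\tfrac23\|P\|_2^2,\qquad\mathbb E_A\tau_b(G)\le e^{-hb}\mu(P).$$

*Proof.* Put $X=P^{1/2}$, $Y=E_AX$, $G=Y^2$ and $F=E_A(X-Y)^2$. The second bound follows from $Y=\sum_{S\cap A=\emptyset}\Pi_SX$.

For the first, put $U=(E_AP)^{1/2}$. Nonnegative scalars satisfy
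$$u^2x^2\le\tfrac23u^3x+\tfrac13x^4,\qquad u^3y\le\tfrac34u^4+\tfrac14y^4.$$
These inequalities pass to traces, because $\operatorname{tr}f(U)g(X)=\sum_{i,j} f(u_i)g(x_j)\langle e_i,e_j'\rangle^2$ in eigenbases of $U$ and $X$. So
$$\operatorname{tr}U^4=E_A\operatorname{tr}U^2X^2\le\tfrac23\operatorname{tr}U^3Y+\tfrac13E_A\operatorname{tr}P^2\le\tfrac12\operatorname{tr}U^4+\tfrac16\operatorname{tr}Y^4+\tfrac13E_A\operatorname{tr}P^2.$$
Since $U^2=Y^2+F$ with both terms positive semidefinite,
$$\operatorname{tr}F^2\le\operatorname{tr}U^4-\operatorname{tr}Y^4\le\tfrac23E_A\operatorname{tr}P^2.\qquad∎$$

**Lemma 7.** Let $P\succeq0$, $0\le a<b$, and $A\sim h$ with $h\le1$. Put $\eta=\exp(-h(\sqrt b-\sqrt a)^2/8)$. One can write $E_AP=G+F$ with $G,F\succeq0$, so that
$$\mathbb E_A\tau_b(G)\le\eta\mu(P),\qquad\mathbb E_A\mu(F)\le\tau_a(P)+\eta\mu(P).$$

*Proof.* Let $B$ attain $\tau_a(P)$. Put $p=1-e^{-h}\ge h/2$ and $\theta=p(\sqrt a+\sqrt b)^2/4$. Set
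$$B_1=\sum_{|S\cap A|\le\theta}\Pi_SB,\qquad B_2=B-B_1.$$
If $i\in A$ lies in exactly one of $S,S'$, then $E_i[(\Pi_SB)^T\Pi_{S'}B]=0$. Hence $E_AP=G+F$ with $G=E_A(B_1^TB_1)$ and $F=E_A(B_2^TB_2)$. Moreover $\tau_b(G)\le\|B_1^{>b}\|_2^2$ and $\mu(F)=\|B_2\|_2^2$.

By Chernoff's bound, a binomial variable of mean $m$ falls on the far side of $\theta$ with probability at most $e^{-(\sqrt m-\sqrt\theta)^2}$. So a set with $|S|>b$ enters $B_1$ with probability at most $\eta$. Likewise, a set with $|S|\le a$ enters $B_2$ with probability at most $\eta$. ∎

We combine the two lemmas with doubling time steps. The schedule is modelled on Grossman and Moshkovitz's algorithm for finding a biased coin [13].

**Proposition 8.** There is an absolute $C_0$ with the following property. Let $P\succeq0$ and $0<t\le1$, let $k\ge1$ be an integer, and put $b=C_0k\log_2^2(k+1)/t$. Then
$$\mathbb E_{A\sim t}\,\tau_b(E_AP)\le e^{-k/20}\|P\|_2.$$

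*Proof.* Put $h=t/k$ and $\mathcal N(P)=(\mu(P)\|P\|_2)^{1/2}\le\|P\|_2$. We prove by induction on $s=0,\dots,k$ that all $P\succeq0$ satisfy
$$\mathbb E_{A\sim sh}\,\tau_b(E_AP)\le e^{-s/20}\mathcal N(P).$$
The case $s=0$ is $\tau_b\le\mu\le\mathcal N$.

For $s\ge1$, put $s_j=2^{j+1}-1$ and let $m$ be maximal with $s_m\le s$. Write $A$ as an independent union $A_0\cup\dots\cup A_m\cup A'$, with $A_j\sim2^jh$ and $A'\sim(s-s_m)h$. Put
$$b_j=C_0(j+1)^2/h\le b,\qquad\eta_j=e^{-C_02^j/8}.$$
Lemma 6 gives $E_{A_0}P=G_0+F_0$. For $1\le j\le m$, Lemma 7 with thresholds $b_{j-1},b_j$ gives $E_{A_j}G_{j-1}=G_j+F_j$.

Each $G_j$ and $F_j$ lies between 0 and a conditional expectation of $P$. So neither $\mu$ nor $\|\cdot\|_2$ exceeds its value at $P$. The lemmas then give $\mathbb E\tau_{b_j}(G_j)\le\eta_j\mu(P)$, and $\mathbb E\mu(F_j)\le2\eta_{j-1}\mu(P)$ for $j\ge1$. Hence
$$\mathcal N(F_0)\le(2/3)^{1/4}\mathcal N(P),\qquad\mathbb E\mathcal N(F_j)\le\sqrt{2\eta_{j-1}}\,\mathcal N(P)\quad(j\ge1).$$

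Now $E_AP=E_{A'}G_m+\sum_jE_{A_{>j}}F_j$. Here $A_{>j}=A_{j+1}\cup\dots\cup A_m\cup A'$ has parameter $(s-s_j)h$ and is independent of $F_j$. By subadditivity, induction and $s<2^{m+2}$,
$$\mathbb E\tau_b(E_AP)\le e^{-s/20}\mathcal N(P)\Big[\eta_me^{2^{m+2}/20}+(2/3)^{1/4}e^{1/20}+\sum_{j\ge1}\sqrt{2\eta_{j-1}}\,e^{2^{j+1}/20}\Big].$$
The middle term is below $0.96$. For large $C_0$ the other terms total less than $0.04$. ∎

To pass from $B$ to $B^TB$ we need approximation in $L^4$.

**Lemma 9.** Let $\|B\|_\infty\le1$.

1. For integers $D\ge1$, $\|B^{>D}\|_4\le C^D\|B^{>D}\|_2^{1/4}$.
2. Let $0<\alpha\le1$, $b\ge1$ and $m=\lceil\alpha b\rceil$. Some $B'$ of degree at most $C_\alpha b$ satisfies $\|B-B'\|_4\le3^m\|B^{>b}\|_2^{1/2}+2^{1-m}$.

*Proof.* On Hilbert-valued functions, $T_\zeta$ contracts $L^2$ for $\operatorname{Re}\zeta\ge0$ and contracts $L^\infty$ for real $\zeta\ge0$. By Stein interpolation [14], it contracts $L^p$ for $|\arg\zeta|<\pi/p$ when $2\le p<\infty$. So $V_z=\sum_Sz^{|S|}\Pi_S$ contracts $L^4$ and $L^6$ for $z$ in
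$$\mathcal U=\{e^{-\zeta}:\zeta\ne0,\ |\arg\zeta|<\pi/6\}\cup\{0\}.$$
This set is open and star-shaped, and it contains $[0,1)$ and the disc $|z|<e^{-\pi\sqrt3}$. As in Pisier's proof of $K$-convexity, Cauchy's estimate on that disc bounds the projection onto degree $j$ by $C^j$. So $\|B^{>D}\|_6\le C^D$, and Hölder's inequality gives part 1.

For part 2, put $s=1/(144b)$ and
$$g(x)=\sum_{j=m}^{2m}\binom{2m}jx^j(1-x)^{2m-j}=x^mg_1(x).$$
The operator $g_1(T_s)$ has norm at most $8^m$ on every $L^p$. On $[0,1]$ we have $0\le1-g(x)\le\min\{1,(4(1-x))^m\}$. So $B-g(T_s)B$ has $L^2$ norm at most $\|B^{>b}\|_2+36^{-m}$ and $L^\infty$ norm at most $9^m$. Its $L^4$ norm is therefore at most $3^m\|B^{>b}\|_2^{1/2}+2^{-m}$.

Since $ms\ge\alpha/144$, we can write $g(T_s)B=T_{\alpha/144}B_1$ with $\|B_1\|_4\le8^m$. Let $\phi$ map the unit disc conformally onto $\mathcal U$ with $\phi(0)=0$, and let $\phi(w_0)=e^{-\alpha/144}$. Expand
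$$V_{\phi(w)}B_1=\sum_jw^jY_j.$$
Then $Y_j$ has degree at most $j$, and $\|Y_j\|_4\le8^m$ by Cauchy's estimate. Take $B'=\operatorname{Re}\sum_{j\le C_\alpha b}w_0^jY_j$. The number $|w_0|<1$ depends only on $\alpha$, so the omitted tail is at most $2^{-m}$ for large $C_\alpha$. ∎

*Proof of Theorem 5.* If $B^TB\preceq I$ and $B'$ has degree at most $D$, then
$$\operatorname{dist}(B^TB,\mathcal S_D)\le3\sqrt R\,\|B-B'\|_4.\tag{8}$$
When $\|B-B'\|_4\le1$, this follows from $|X^TY|\le\sqrt R\,|X||Y|$ and Hölder. Otherwise it follows from $0\in\mathcal S_D$.

(a) Write $A=A_1\cup A_2$ with $A_1,A_2\sim t/2$. Apply Proposition 8 to $A_1$, with threshold $a=2C_0k\log_2^2(k+1)/t$. Then apply Lemma 7 to $E_{A_1}P$ and $A_2$, with $b=4a$. This gives $E_AP=G+F$, where $0\preceq G,F\preceq I$ and
$$\mathbb E\tau_b(G)\le e^{-tb/64},\qquad\mathbb E\|F\|_2^2\le\mathbb E\mu(F)\le e^{-k/20}+e^{-tb/64}.$$
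Apply Lemma 9(2), with $\alpha=t/1000$, to an optimal factor of $G$. If $C_\alpha b\le D$, then (8) gives
$$\mathbb E\operatorname{dist}(G,\mathcal S_D)^2\le CR\,(9^{\alpha b}e^{-tb/128}+4^{-\alpha b})\le CRe^{-tb/1000}.$$
For large $D$ we may take $k$ of order $D/\log^2D$. For bounded $D$ the claim is trivial.

(b) Write $A=A_1\cup A_2$ with $A_1\sim1$ and $A_2\sim t-1$. Apply Proposition 8 to $A_1$ with $k=\lceil tD\rceil$. Since $t\ge C\log D$, its threshold satisfies $be^{1-t}\le e^{-t/2}$. For $|S|\le b$ we therefore have
$$\Pr(|S\setminus A_2|>D)\le(be^{1-t})^D\le e^{-tD/2}.$$
By (7), $\mathbb E\tau_D(E_AP)\le2e^{-tD/20}$. Lemma 9(1) and (8) bound the mean squared distance by $9RC^{2D}(2e^{-tD/20})^{1/4}$. This suffices, because $t$ exceeds a large constant. ∎

## 4. Pseudo-calibration is feasible for every small SDP

Truncating a planted density to low degree is the pseudo-calibration of [6]. The next theorem replaces the problem-specific proof of positivity.

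**Theorem 10.** Let $t,D,\delta$ be as in Theorem 5, and let $\mathcal X\subset\mathbb R^m$ be finite. Suppose that for each $A\subseteq[n]$ we have a linear map $\Lambda_A:\mathbb R^{\mathcal X}\to L^2(\Omega)$ such that:

- **(P)** $\mathbb E[s^2\Lambda_Aq]\ge0$ whenever $q\ge0$ and $s$ is bounded and of degree at most $D$;
- **(N)** $\mathbb E_{A\sim t}\|\Lambda_Aq\|_2^2\le2\|q\|_\infty^2$ for all $q$.

Put $\tilde q=\mathbb E_{A\sim t}E_A\Lambda_Aq$. Let $\tilde z$ be the result of applying this map to the coordinate functions on $\mathcal X$.

Then for every SDP relaxation $K$ of $\mathcal X$ of size $R$, there are $\bar z\in\operatorname{conv}\mathcal X$ and $\xi:\Omega\to[0,\infty)$ with $\mathbb E\xi\le2R^3\delta$ such that
$$\frac{\tilde z+\xi\bar z}{\tilde1+\xi}\in K\tag{9}$$
wherever the denominator is positive. This remains true if $\tilde z,\tilde1,\xi$ are replaced by their conditional expectations on any $\sigma$-field.

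*Proof.* Choose a feasible lift $(z,w_z)$ for each $z\in\mathcal X$, and put $Q_z=Q(z,w_z)$. Restrict these matrices to the sum of their ranges, which can only decrease $R$.

We rescale in the spirit of [15]. Choose a convex combination $\sum\lambda_zQ_z$ of maximal determinant, and apply a congruence that makes it $I$. First-order optimality gives $\operatorname{tr}Q_z\le R$, so every entry of $Q_z$ is at most $R$ in absolute value. Put $\bar z=\sum\lambda_zz$.

Apply $\Lambda_A$ entrywise to $z\mapsto Q_z$, and call the result $M_A$. By (N), $\mathbb E_A\|M_A\|_2^2\le2R^3$. By (P), every bounded $B$ of degree at most $D$ satisfies
$$\mathbb E\operatorname{tr}(M_AB^TB)=\sum_z\mathbb E\big[\|BQ_z^{1/2}\|_F^2\,\Lambda_A\mathbf 1_z\big]\ge0.$$

Let $P$ be the pointwise projection onto the negative eigenspace of $\tilde Q=\mathbb E_AE_AM_A$, and put $\xi=-\operatorname{tr}(\tilde QP)$. Then $\tilde Q+\xi I\succeq0$. By Theorem 5 and Cauchy–Schwarz,
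$$\mathbb E\xi=-\mathbb E_A\mathbb E\operatorname{tr}(M_A\,E_AP)\le R\,\mathbb E_A\big[\|M_A\|_2\operatorname{dist}(E_AP,\mathcal S_D)\big]\le\sqrt2R^3\delta.$$

Finally, take the affine combination of the lifts with coefficients $(\widetilde{\mathbf 1_z}+\xi\lambda_z)/(\tilde1+\xi)$. It lies in $\mathcal A$, its matrix is $(\tilde Q+\xi I)/(\tilde1+\xi)\succeq0$, and it projects to (9). Conditional expectation preserves $\tilde Q+\xi I\succeq0$, which proves the last claim. ∎

## 5. Proof of Theorem 2

We use a version of the planted affine planes model of [7] that also matches the fourth Gaussian moment. Let $d=\lceil\gamma n\rceil$. Site $i$ owns a standard Gaussian vector $g_i\in\mathbb R^d$, and $W$ is the Gram matrix of the vectors $g_i/|g_i|$.

**The planted model.** For small $\theta>0$, define $Y_0>0$ by letting $Y_0^2=1-\theta$ with probability $2/(2+\theta^2)$, and $Y_0^2=1+2/\theta$ otherwise. Then $\mathbb EY_0^2=1$ and $\mathbb EY_0^4=3$.

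Let $\varphi$ be the density of $\sqrt{1-\theta}\,Y_0+\sqrt\theta\,Z$ with respect to standard Gaussian measure, where $Z$ is an independent standard Gaussian. This density is bounded. Its orthonormal Hermite expansion $\varphi=\sum a_jh_j$ has $a_0=1$ and $a_2=a_4=0$, and $a_1\to1$ as $\theta\to0$. Fix $\theta$ and $t\in(0,1]$ with
$$\beta_*:=e^{-2t}a_1^2>\beta.$$

Take $x$ uniform in $\{\pm1\}^n$ and $u$ a uniform unit vector. Put $\ell_i=\varphi(x_i\langle u,g_i\rangle)$. With $D=\lfloor c'n\rfloor$, define for all $A$
$$\Lambda_Aq=\sum_{|T|\le2D}\mathbb E_{x,u}\Big[q(x)\prod_{i\in T}(\ell_i-1)\Big].$$
This is the part of degree at most $2D$ of $\mathbb E_{x,u}[q(x)\prod_i\ell_i]$, so (P) holds. Passing to $\tilde q$ multiplies the term $T$ by $e^{-t|T|}$.

**Norm estimates.** Let $s=\langle u,u'\rangle$ for an independent copy $u'$. Put
$$\kappa_{\rm o}=\sum_{j\text{ odd}}a_j^2s^j=O(|s|),\qquad\kappa_{\rm e}=\sum_{j\ge2\text{ even}}a_j^2s^j=O(s^6).$$
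The terms of $\Lambda_Aq$ are orthogonal. In terms of the Fourier coefficients of $q$, the term $T$ has squared norm
$$\sum_{S\subseteq T}\hat q(S)^2\,\mathbb E\big[\kappa_{\rm o}^{|S|}\kappa_{\rm e}^{|T\setminus S|}\big].$$
Fix $S$ with $|S|=a$, and sum over $T$ with $|T\setminus S|=j$. By Cauchy–Schwarz and $\mathbb Es^{2r}\le(2r/d)^r$, the coefficient of $\hat q(S)^2$ is at most
$$\binom njC^{a+j}(2a/d)^{a/2}(12j/d)^{3j}\le(C'a/n)^{a/2}(C'j^2/n^2)^j.\tag{10}$$
For small $c'$, the first factor on the right is at most 1, and the second sums to $O(n^{-2})$ over $1\le j\le2D$. This proves (N), and also $\|\tilde1-1\|_2=O(1/n)$.

Now take $q=x_1x_2$. By (10), the terms with $T\ne\{1,2\}$ have total squared norm $O(n^{-3})$. The remaining term of $\tilde q$ is
$$e^{-2t}\sum_{j,k\text{ odd}}a_ja_k\,\mathbb E_u[h_j(\langle u,g_1\rangle)h_k(\langle u,g_2\rangle)].$$
These summands are orthogonal, with squared norms at most $a_j^2a_k^2\,\mathbb Es^{j+k}$. Those with $j+k\ge6$ contribute $O(n^{-3})$.

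Condition on the directions $g_i/|g_i|$. The summand $(1,1)$ is $\beta_*\langle g_1,g_2\rangle/d$, and it becomes $(\beta_*+o(1))W_{12}$. The summands $(1,3)$ and $(3,1)$ are rotation invariant and linear in one vector, so they become constant multiples of $W_{12}$. Their norms are $O(1/n)$ while $\|W_{12}\|_2=d^{-1/2}$, so these multiples are $o(1)$. Summing over all pairs, the conditioned $\tilde z$ satisfies
$$\mathbb E|\tilde z-\beta_nW|^2=O(1/n)\quad\text{for some numbers }\beta_n\to\beta_*.$$

**Part 1.** Apply Theorem 10 in case (a). For small $c$, $\mathbb E\xi$ is smaller than any inverse power of $n$. Also $|\bar z|\le n$, $|W|=O_P(\sqrt n)$ and $\tilde1=1+O_P(1/n)$. So whp (9) gives $X\in K$ with $|X-\beta_nW|=o_P(1)$. Hence
$$\beta W=\frac{\beta}{\beta_n}X+\Big(1-\frac\beta{\beta_n}\Big)X'\quad\text{with }|X'|=o_P(1).$$
By (1) and convexity, whp $\beta W\in K$.

**Part 2.** We use the top-eigenspace reduction of [7, 8]. Complete $J$ to a GOE matrix by adding an independent diagonal. Let $\Gamma$ be the $n\times d$ matrix with rows $g_i$. The column space of $\Gamma$ and the span of the top $d$ eigenvectors of $J$ are both uniformly distributed, so we may couple them to coincide.

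Choose $\gamma$ small in terms of $\varepsilon$. By the semicircle law, whp $\lambda_d(J)\ge(2-\varepsilon)\sqrt n$, and so
$$\operatorname{tr}(J\,\Gamma\Gamma^T/d)\ge(2-\varepsilon-o_P(1))n^{3/2}.$$
We have $W=\Theta(\Gamma\Gamma^T/d)\Theta$ for a diagonal $\Theta$ with $\|\Theta-I\|_{\rm op}=o_P(1)$. Since $\|J\|_{\rm op}$ and $\operatorname{tr}J$ are $O_P(\sqrt n)$,
$$\sum_{i<j}J_{ij}W_{ij}\ge(1-\varepsilon/2-o_P(1))n^{3/2}.$$
Now apply part 1 with this $\gamma$ and $\beta=1-\varepsilon/2$. ∎

For small $\varepsilon$, the last inequality also shows that whp $\beta W\notin\mathrm{CUT}_n$.

## 6. Proof of Theorem 3

Encode $G$ by $y\in\{\pm1\}^{\binom n2}$, with $y_{ij}=1$ for edges. Site $i$ owns the pairs containing $i$. For an edge set $H$, let $V(H)$ be the set of vertices it touches, and let $v(H)=|V(H)|$. The character $\chi_H=\prod_{ij\in H}y_{ij}$ has degree $v(H)$.

Put $t=\varepsilon\ln n$ and $D=\lfloor\frac\varepsilon2\log_2n\rfloor$. Given $A\sim t$, set $x_i=0$ on $A$, and let the other $x_i$ be independent Bernoulli$(n^{-1/2})$. Unconditionally, the $x_i$ are independent Bernoulli$(p)$ with $p=n^{-1/2-\varepsilon}$. Define
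$$\Lambda_Aq=\sum_{v(H)\le2D}\chi_H\ \mathbb E\Big[q(x)\prod_{i\in V(H)}x_i\ \Big|\ A\Big].$$

Let $Y$ be a random graph with a clique planted on $x$. If $s$ has degree at most $D$, then $\mathbb E[s^2\Lambda_Aq]=\mathbb E[q(x)s(Y)^2\mid A]$. So (P) holds.

For $v\le2D$, at most $(n2^D)^v$ edge sets have $v(H)=v$. Each avoids $A$ with probability $n^{-\varepsilon v}$. Therefore
$$\mathbb E_A\|\Lambda_Aq\|_2^2\le\|q\|_\infty^2\sum_{v\le2D}(n2^D)^vn^{-\varepsilon v}n^{-v}\le\|q\|_\infty^2\sum_{v\ge0}n^{-\varepsilon v/2},$$
which gives (N) for large $n$.

Since $E_A\Lambda_Aq=\Lambda_Aq$, the function $\tilde q$ is given by the same formula without conditioning on $A$. Write $\tilde X$ for $\tilde z$. For $v=v(H)\le2D$, the coefficient of $\chi_H$ is $p^v$ in $\tilde1$ and $p^v(v+(n-v)p)$ in $\operatorname{tr}\tilde X$. The same count gives
$$\|\tilde1-1\|_2=o(1),\qquad\|\operatorname{tr}\tilde X-np\|_2=o(np).$$

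For $i\ne j$, put $w=|V(H)\cup\{i,j\}|$. The coefficient of $\chi_H$ in $(1-y_{ij})\tilde X_{ij}$ is
$$p^w\big(\mathbf 1[v(H)\le2D]-\mathbf 1[v(H\triangle\{ij\})\le2D]\big).$$
It vanishes unless $w\in\{2D+1,2D+2\}$. Summing over these two values,
$$\|(1-y_{ij})\tilde X_{ij}\|_2^2\le\sum_w(n2^{D+1}p^2)^w\le2n^{-2\varepsilon D}.$$
By Markov's inequality and a union bound, whp $|\tilde X_{ij}|\le n^{-\varepsilon D/2}$ on all non-edges.

Now apply Theorem 10 in case (b). If the absolute constant $c$ is small enough, whp $\xi\le n^{-2c\varepsilon^2\log n}$. The entries of $\bar z$ lie in $[0,1]$, so the point (9) has the required properties. ∎

**Optimality of the size.** Put $r=\lceil3\log_2n\rceil$. Take the convex hull, over $0\le k\le n$, of the level-$r$ Sherali–Adams relaxations of $\{x:\sum x_i=k\}$. This is a linear program of size $n^{O(\log n)}$.

Whp every $r$-tuple of vertices contains a repetition or a non-edge. Summing the nonnegative moments over all $r$-tuples gives
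$$k^r\le\binom r2k^{r-2}\Big(k+2\sum_{ij\notin E}X_{ij}\Big).$$
So this relaxation certifies $\omega(G)\le\max_k(3k/2-k^2/r^2)=O(\log^2n)$.

## References

1. E. Speakman, J. Lee. Quantifying double McCormick. arXiv:1508.02966.
2. D. Lewandowski, D. Kurowicka, H. Joe. Generating random correlation matrices based on vines and extended onion method. *J. Multivariate Anal.*, 2009. R. Muirhead. *Aspects of Multivariate Statistical Theory*, §5.1. Wiley, 1982.
3. C.-W. Ko, J. Lee, E. Steingrímsson. The volume of relaxed Boolean-quadric and cut polytopes. *Discrete Math.*, 1997.
4. J. Lee, D. Skipper. Volume computation for sparse Boolean quadric relaxations. arXiv:1703.02444. See also *Exact volume computation for Boolean quadric polytopes of series-parallel graphs*, arXiv:2610.00734.
5. D. Avis, L. Devroye, A. Deza. On the volumes of the elliptope, metric polytope, and cut polytope. arXiv:2604.16735.
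6. B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. FOCS 2016.
7. M. Ghosh, F. Jeronimo, C. Jones, A. Potechin, G. Rajendran. Sum-of-squares lower bounds for Sherrington–Kirkpatrick via planted affine planes. FOCS 2020.
8. A. Bandeira, D. Kunisky, A. Wein. Computational hardness of certifying bounds on constrained PCA problems. ITCS 2020.
9. J. R. Lee, P. Raghavendra, D. Steurer. Lower bounds on the size of semidefinite programming relaxations. STOC 2015.
10. J. Brown-Cohen, P. Raghavendra. Extended formulation lower bounds for refuting random CSPs. SODA 2020.
11. *Exponential lower bounds on semidefinite programming relaxations for CSPs*. arXiv:2612.02300.
12. S. Hopkins, P. Kothari, A. Potechin, P. Raghavendra, T. Schramm, D. Steurer. The power of sum-of-squares for detecting hidden structures. FOCS 2017.
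13. O. Grossman, D. Moshkovitz. Amplification and derandomization without slowdown. FOCS 2016.
14. E. M. Stein. *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Ch. III. Princeton, 1970.
15. J. Briët, D. Dadush, S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. *Math. Program.*, 2015.
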